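\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ithm}{Theorem}
\renewcommand{\theithm}{\Alph{ithm}}
\newtheorem{icor}[ithm]{Corollary}

\newcommand{\pfbegin}{\noindent{\em Proof:}\;}
\newcommand{\pfend}{$\Box$\medskip}
\newcommand{\ra}{\rightarrow}
\newcommand{\lra}{\longrightarrow}
\newcommand{\iso}{\stackrel{\sim}{\ra}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\hO}{\widehat{\mathcal{O}}}
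\newcommand{\gW}{\mathfrak{W}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\WD}{WD}
\DeclareMathOperator{\val}{val}

\title[Weight-monodromy for generic cohomology]{The weight-monodromy
conjecture for the generic part of the cohomology of Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the weight-monodromy conjecture, at the places above a prime
$p\neq l$, for the part of the $l$-adic cohomology of a projective Shimura
variety on which $G(\Q_p)$ acts by generic representations. The level and the
type of the Shimura variety are arbitrary, and the types $E_6$ and $E_7$ are
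included. We deduce that the Weil-Deligne representations in this part of the
cohomology are independent of $l$. We also show that, at every prime $p$, the
conjecture holds for a proportion of the whole cohomology which tends to $1$ as
the level at $p$ shrinks. The proof uses neither a moduli problem nor the trace
formula.
\end{abstract}

\maketitle

\section*{Introduction}

The compatibility of local and global Langlands correspondences proved by
Taylor and Yoshida \cite{ty} rests on one geometric fact: the cuspidal part of
the cohomology of certain unitary Shimura varieties satisfies Deligne's
weight-monodromy conjecture. Here we prove the corresponding fact for
projective Shimura varieties of every type.

Let $(G,\CD)$ be a Shimura datum with reflex field $E$, whose Shimura varieties
$\Sh_U$ are projective of dimension $d$. We make the usual assumption that the
centre of $G$ has the same split rank over $\Q$ as over $\R$. Write
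\[ \varinjlim_U H^i(\Sh_U\times_E E^{ac},\Q_l^{ac})
   =\bigoplus_\pi \pi\otimes R^i_l(\pi), \]
where $\pi$ runs over the irreducible admissible representations of
$G(\A^\infty)$ and $R^i_l(\pi)$ is a finite dimensional representation of
$\Gal(E^{ac}/E)$. We call $\pi_p$ {\em generic} if $G\times\Q_p$ is
quasi-split and $\pi_p$ has a Whittaker model. This local condition takes the
place of the assumption in \cite{ty} that $\pi$ has cuspidal base change to
$GL_n$.

\begin{ithm}\label{A}
Suppose that $p\neq l$ and that $\pi_p$ is generic. Then $\pi$ occurs only in
degree $d$, and for every place $v|p$ of $E$ the restriction of $R^d_l(\pi)$ to
$\Gal(E_v^{ac}/E_v)$ is pure of weight $d$. That is, the $\pi$-part of the
cohomology satisfies the weight-monodromy conjecture at $v$.
\end{ithm}

\begin{icor}
Under the same assumptions, the Frobenius semisimple Weil-Deligne
representation attached to $R^d_l(\pi)$ at $v$, including its monodromy
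operator, is independent of $l\neq p$.
\end{icor}

The next result needs no assumption on $G\times\Q_p$.

\begin{ithm}
Let $v$ be a place of $E$ above $p\neq l$, and fix a neat level away from $p$.
At principal level $p^{2m}$, the total cohomology of the Shimura variety has a
direct summand which satisfies the weight-monodromy conjecture at $v$ and whose
share of the dimension tends to $1$ as $m\ra\infty$.
\end{ithm}

The argument of \cite{ty} lowers the level at $p$ until there is a semistable
model. We raise the level instead. For all large $m$, a generic $\pi_p$
contains a character of the $m$-th principal congruence subgroup built from a
regular nilpotent element $\xi$ of $(\Lie G)^\vee$. So $R^i_l(\pi)$ is a
summand of the cohomology of a very wildly ramified sheaf $\CL_{\xi,m}$ of rank
one. We show that this sheaf obeys a principle of stationary phase. Let
$\theta$ be the geometric Sen operator of the $p$-adic tower. Wherever
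$\xi\circ\theta\neq0$, the variety is swept out by small discs on which
$\CL_{\xi,m}$ has no cohomology. The locus $\xi\circ\theta=0$ is a single fibre
of the Hodge-Tate period map, and we construct an integral model on which it
specialises to a finite set. The whole cohomology of $\CL_{\xi,m}$ is then
carried by a direct summand of the nearby cycles with finite support. The
purity of such a summand is a local question, which tilting moves to
characteristic $p$. The method applies to many $p$-adic towers besides Shimura
varieties (theorem \ref{tower}).

For the unitary Shimura varieties used to construct Galois representations,
theorem \ref{A} goes back to \cite{ty} and to Caraiani \cite{car}. Their
proofs need explicit integral models, Igusa varieties and trace formula
comparisons. As far as we know, theorem \ref{A} is the first case of the
conjecture in the middle degree for Shimura varieties of type $E_6$ or $E_7$ at
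a place of bad reduction. Other known cases in mixed characteristic include
surfaces \cite{rz}, varieties uniformised by Drinfeld's space \cite{ito},
complete intersections in toric varieties \cite{s1} and hyper-K\"ahler
varieties \cite{iz}. The concentration in degree $d$ falls out along the way.
For vanishing theorems of this kind, with genericity imposed on the
$L$-parameter, see \cite{cs} and \cite{dhkz}.

Several ideas are borrowed. The geometric Sen operator is due to Pan
\cite{pan} and Rodr\'{\i}guez Camargo \cite{rc1}, \cite{rc2}, and is closely
related to the $p$-adic Simpson correspondence of \cite{fa} and \cite{lz}. The
characters of congruence subgroups are those of Rodier \cite{ro}; see also
\cite{mw}. Stationary phase for wild $l$-adic sheaves on $p$-adic discs appears
in Ramero's work \cite{ra}. Our integral model imitates the formal models of
\cite{s4}. Proposition \ref{punct} is a variant of the local weight-monodromy
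theorem of Hansen and Zavyalov \cite{hz}, and we follow their method, which
builds on \cite{s1}.

We do not prove the weight-monodromy conjecture in general, nor for the whole
cohomology of a Shimura variety. Our method does not give purity for an
individual $\pi$ with $\pi_p$ non-generic. We treat only constant
coefficients, projective varieties and $l\neq p$.

\section{The main theorem}

Let $l\neq p$ be primes. We denote an algebraic closure of a field $F$ by
$F^{ac}$. The letter $K$ stands for a finite extension of $\Q_p$, with integers
$\CO_K$ and residue field $k$, and $C$ for the completion of $K^{ac}$. The
valuation $\val$ is normalised by $\val(p)=1$. A {\em geometric point} is a
point with values in a complete algebraically closed extension $C'$ of $C$.
We fix a compatible system of $p$-power roots of unity in $C$, and an injective
character
\[ \psi:\Q_p/\Z_p\lra(\Q_l^{ac})^\times. \]
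Rigid spaces are regarded as adic spaces. Statements about their $l$-adic
cohomology are proved with finite coefficients and follow on passing to the
limit.

A continuous finite dimensional $l$-adic representation of $\Gal(K^{ac}/K)$ is
{\em pure of weight $w$} if, for every $j$, the eigenvalues of a lift of
geometric Frobenius on the $j$-th graded piece of the monodromy filtration are
Weil $(\#k)^{w+j}$-numbers. This agrees with the definition in section 1 of
\cite{ty}. Purity passes to direct summands and may be checked after a finite
extension of $K$.

Let $(G,\CD)$, $E$, $d$ and $R^i_l(\pi)$ be as in the introduction. The
decomposition which defines $R^i_l(\pi)$ comes from Matsushima's formula. To
say that $\pi_p$ is generic is to say that there are a Borel subgroup $B=TN$ of
$G\times\Q_p$ and a linear form $\xi:\Lie N\ra\Q_p$ such that
\begin{itemize}
\item $\xi$ vanishes on $[\Lie N,\Lie N]$ and is non-zero on every absolute
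simple root space;
\item and $\Hom_{N(\Q_p)}(\pi_p,\psi\circ\xi\circ\log)\neq(0)$.
\end{itemize}

\begin{thm}\label{mt}
Suppose that $\pi_p$ is generic and let $v|p$ be a place of $E$. Then
$R^i_l(\pi)=(0)$ for $i\neq d$, and $R^d_l(\pi)|_{\Gal(E_v^{ac}/E_v)}$ is pure
of weight $d$.
\end{thm}

\begin{cor}\label{indep}
Let $\pi$ be an irreducible admissible complex representation of
$G(\A^\infty)$ with $\pi_p$ generic, and let $v|p$. Let $l,l'\neq p$ be primes,
and choose $\imath:\Q_l^{ac}\iso\C$ and $\imath':\Q_{l'}^{ac}\iso\C$. Then
\[ \imath\WD\bigl(R^d_l(\imath^{-1}\pi)|_{\Gal(E_v^{ac}/E_v)}\bigr)^{F\text{-ss}}
\cong \imath'\WD\bigl(R^d_{l'}((\imath')^{-1}\pi)|_{\Gal(E_v^{ac}/E_v)}
\bigr)^{F\text{-ss}}. \]
\end{cor}

\begin{thm}\label{asym}
Fix a place $v|p$ of $E$, a neat open compact subgroup
$U^p\subset G(\A^{\infty,p})$ and an embedding $G\times\Q_p\subset GL_r$. Set
$U_m=G(\Q_p)\cap(1+p^mM_r(\Z_p))$ and
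$H^i_m=H^i(\Sh_{U^pU_{2m}}\times_EE_v^{ac},\Q_l^{ac})$. Then $H^d_m$ has a
direct summand $V_m$ which is pure of weight $d$ and satisfies
\[ \lim_{m\ra\infty}\frac{\dim V_m}{\sum_i\dim H^i_m}=1. \]
\end{thm}

All three statements will follow from a theorem on $p$-adic towers, which we
now formulate.

Let $Y$ be a smooth rigid space over $C$, and let $\hO$ be the completed
structure sheaf on its pro-\'etale site \cite{s2}. To a $\Z_p$-local system
$\LL$ of rank $r$ on $Y$ is attached its {\em geometric Sen operator}
$\theta$, a global section of $\End(\LL)\otimes\Omega^1_Y\otimes\hO$. We need
two of its properties (see \cite{rc1}, and section 3 of \cite{pan}).
\begin{itemize}
\item[(S1)] Its formation commutes with pull-back along morphisms of smooth
rigid spaces, and with extension of $C$.
\item[(S2)] Let $Y$ be the circle $\T=\{|T|=1\}$, let $\T_\infty$ be the cover
defined by the $p$-power roots of $T$, and let $\gamma$ be the standard
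generator of its Galois group. Suppose that $(\LL\otimes\hO)(\T_\infty)$ has a
basis on which $\gamma$ acts by a matrix
$Q\in1+p^2M_r(\CO_C\langle T^{\pm1}\rangle)$. Then $\theta(T\,d/dT)$ has matrix
$\log Q$ in this basis.
\end{itemize}
The sign in (S2) is a convention and will play no role.

Now let $X/K$ be smooth and projective of pure dimension $d$. Let $U$ be a
closed subgroup of $GL_r(\Z_p)$, let $X_\infty\ra X$ be a pro-finite \'etale
$U$-torsor, and let $\LL$ be the associated local system. Set
\[ U_m=U\cap(1+p^mM_r(\Z_p)),\qquad X_m=X_\infty/U_m. \]
Since $\LL$ is trivialised on $X_\infty$, each geometric point
$x\in X_\infty(C')$ gives a linear map $\theta_x:T_xX\ra M_r(C')$.

Put $\Xi=\Hom_{\Z_p}(M_r(\Z_p),\Z_p)$. For $\xi\in\Xi$ and $m\geq1$ the formula
\[ \chi_{\xi,m}(u)=\psi\bigl(p^{-2m}\xi(u-1)\bigr) \]
defines a character of $U_m/U_{2m}$. Let $\CL_{\xi,m}$ be the
$\chi_{\xi,m}$-eigensheaf in the direct image of $\Q_l^{ac}$ under
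$X_{2m}\ra X_m$. It is lisse of rank one, its dual is $\CL_{-\xi,m}$, and its
cohomology is the $\chi_{\xi,m}$-eigenspace in the cohomology of $X_{2m}$.

\begin{thm}\label{tower}
Let $\xi_0\in\Xi$. Suppose that
\begin{enumerate}
\item the canonical bundle $\omega$ of $X$ is ample;
\item $\theta_x$ is injective for every geometric point $x$ of $X_\infty$;
\item and there is a finite set $\Sigma$ of subspaces of $M_r(C)$ such that,
for every geometric point $x$ with $\xi_0\circ\theta_x=0$, the image of
$\theta_x$ is the base change of a member of $\Sigma$.
\end{enumerate}
Then there is an integer $m_0$ with the following property. If $m\geq m_0$ and
$\xi\equiv\xi_0\bmod p^{m_0}$, then $H^i(X_m\times_KK^{ac},\CL_{\xi,m})$ is
zero for $i\neq d$ and pure of weight $d$ for $i=d$.
\end{thm}

In section \ref{shim} we deduce the results on Shimura varieties from this
theorem. Sections \ref{models} and \ref{comp} prove it.

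\section{Shimura varieties}\label{shim}

Fix $v|p$ and put $K=E_v$ and $\fg=\Lie G\otimes\Q_p$. Choose an embedding
$G\times\Q_p\subset GL_r$ and a neat open compact subgroup
$U^p\subset G(\A^{\infty,p})$. Put $U=G(\Q_p)\cap GL_r(\Z_p)$ and
\[ X=\Sh_{U^pU}\times_EK,\qquad X_\infty=\varprojlim_m\Sh_{U^pU_m}\times_EK. \]
Our assumption on the centre ensures that $X_\infty\ra X$ is a $U$-torsor. Each
geometric component of $X$ is a compact quotient of a bounded symmetric domain
by a group acting freely, so $\omega$ is ample. The only other geometric input
is the following theorem of Rodr\'{\i}guez Camargo (section 4.2 of \cite{rc2}).
It holds for every Shimura datum and relies on \cite{lz} and \cite{dllz}.

\begin{thm}\label{rc}
For each geometric point $x\in X_\infty(C')$, the map $\theta_x$ is an
isomorphism from $T_xX$ onto the nilpotent radical $\fn_x$ of a parabolic
subalgebra $\fp_x\subset\fg\otimes C'$. The $\fp_x$ lie in a single conjugacy
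class, which is determined by the Hodge cocharacter.
\end{thm}

The assignment $x\mapsto\fp_x$ is the Hodge-Tate period map. For $\xi\in\Xi$
let $f_\xi\in[\fg,\fg]$ be the element which represents $\xi|_{[\fg,\fg]}$
under the Killing form.

\begin{cor}\label{regular}
If $f_{\xi_0}$ is regular nilpotent or regular semisimple, then the hypotheses
of theorem \ref{tower} hold.
\end{cor}

\pfbegin
Only (3) remains to be checked. The orthogonal complement of $\fn_x$ in the
derived algebra is the intersection of that algebra with $\fp_x$. Hence
$\xi_0\circ\theta_x=0$ if and only if $f_{\xi_0}\in\fp_x$. In that case
$f_{\xi_0}$ lies in a Borel subalgebra contained in $\fp_x$. A regular element
lies in only finitely many Borel subalgebras, all defined over $\Q_p^{ac}$, and
each of these lies in exactly one parabolic of a given class.
\pfend

\begin{lem}\label{whit}
Suppose that $\pi_p$ is generic. For a suitable embedding
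$G\times\Q_p\subset GL_r$ there is $\xi\in\Xi$, with $f_\xi$ regular nilpotent,
such that $\pi_p|_{U_m}$ contains $\chi_{\xi,m}$ for all large $m$.
\end{lem}

\pfbegin
Let $B=TN$ and $\xi$ be as in the definition of genericity, let $B^-$ be the
opposite Borel subgroup, and let $\lambda$ be the sum of the positive coroots.
Choose the embedding so that $\lambda$ is diagonal. Conjugation by $\lambda$
gives gradings $M_r(\Q_p)=\bigoplus_jM(j)$ and $\fg=\bigoplus_j\fg(j)$. Here
$\Lie N=\bigoplus_{j\geq2}\fg(j)$, and $\fg(2)$ is geometrically the sum of the
simple root spaces. Extend $\xi|_{\fg(2)}$ linearly to $M(2)$, and by zero to
the other $M(j)$. Conjugating the Whittaker functional by a power of
$\lambda(p)$ multiplies $\xi$ by a power of $p^2$, so we may assume that
$\xi\in\Xi$. The element $f_\xi$ lies in $\fg(-2)$ and has a non-zero component
in each negative simple root space. It is therefore regular nilpotent. The
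grading also shows that
\[ \xi(n-1)=\xi(\log n)\quad(n\in N(\Q_p)),\qquad
   \xi(b-1)=0\quad(b\in B^-(\Q_p)). \]

For large $m$ the group $U_m$ lies in the open cell $NB^-$. The factorisation
of an element of $1+p^mM_r(\Z_p)$ into block triangular matrices is unique and
takes place inside $1+p^mM_r(\Z_p)$. Hence $U_m=(U_m\cap N)(U_m\cap B^-)$.

Put $t=\lambda(p^m)$ and $J=t^{-1}U_mt$. Then $J=(J\cap N)(J\cap B^-)$ and
$J\cap B^-\subset U_m$. Moreover
\[ \chi'(g):=\chi_{\xi,m}(tgt^{-1})=\psi(\xi(g-1))\qquad(g\in J). \]
Thus $\chi'$ equals $\psi\circ\xi\circ\log$ on $J\cap N$ and is trivial on
$J\cap B^-$. Choose $w\in\pi_p$ on which the Whittaker functional is non-zero,
and take $m$ so large that $U_m$ fixes $w$. With measures of total mass one, set
\[ w'=\int_J\chi'(g)^{-1}gw\,dg=\int_{J\cap N}\chi'(n)^{-1}nw\,dn. \]
The Whittaker functional takes the same value on $w'$ as on $w$. So $tw'$ is a
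non-zero vector on which $U_m$ acts by $\chi_{\xi,m}$.
\pfend

We can now deduce theorem \ref{mt}. Choose the embedding and $\xi$ as in the
lemma, and take $U^p$ small enough to fix a non-zero vector of $\pi^p$. For
large $m$ the lemma shows that $R^i_l(\pi)|_{\Gal(K^{ac}/K)}$ is a direct
summand of $H^i(X_m\times_KK^{ac},\CL_{\xi,m})$. Corollary \ref{regular} and
theorem \ref{tower} give the result.

Next we prove corollary \ref{indep}, arguing as in \cite{ty}. Choose a neat
level at which $\pi$ has non-zero invariants. Choose an element $e$ of the
complex Hecke algebra of that level which projects the cohomology onto its
$\pi$-part. Saito \cite{sa} proves that the alternating trace of an algebraic
correspondence composed with an element $\sigma$ of the Weil group is rational
and independent of $l\neq p$. Apply this to the Hecke correspondences which
make up $e$. Since $\pi$ occurs only in degree $d$, we find that the two Weil
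group representations have the same semisimplification. Both Weil-Deligne
representations are pure, and by lemma 1.4(4) of \cite{ty} a pure Frobenius
semisimple Weil-Deligne representation is determined by its semisimplification.

Finally we prove theorem \ref{asym}. The set of $\xi\in\Xi$ with $f_\xi$
regular semisimple is open and has full Haar measure. Given $\epsilon>0$,
choose a compact subset of it of measure greater than $1-\epsilon$. For large
$m$, the conclusion of theorem \ref{tower} holds for every $\xi$ in this
subset. The group $U_m/U_{2m}$ embeds in $M_r(\Z/p^m\Z)$, so
$\xi\mapsto\chi_{\xi,m}$ is a homomorphism from $\Xi$ onto its character group.
Hence the conclusion holds for a proportion at least $1-\epsilon$ of all the
characters. Let $V_m$ be the sum of the eigenspaces for which it holds.

Each of these has dimension $[U:U_m]\,|e(X)|$, where the Euler characteristic
$e(X)$ is non-zero by the Gauss-Bonnet formula. Every other eigenspace has
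total dimension at most $c[U:U_m]$, where $c$ is the number of simplices in a
triangulation of $\Sh_{U^pU}(\C)$. As $\epsilon$ is arbitrary, the theorem
follows.

\section{Integral models}\label{models}

From now on we work in the setting of theorem \ref{tower}. We are free to
replace $K$ by a finite extension, and $(X,U)$ by some $(X_{m_1},U_{m_1})$.

We regard $X_\infty\times C$ as an object of the pro-\'etale site of the rigid
space $X\times C$. Its topological space is the inverse limit of those of the
$X_m\times K'$, with $K'/K$ finite. If $s$ and $s'$ are sections of $\hO$ over
an open subset, then $|s|\leq|s'|\neq0$ is an open condition, as one sees by
approximating them pro-\'etale locally. The value of $s$ at a point $x$ is
fixed by the absolute Galois group of the residue field of $x$. By the
Ax-Sen-Tate theorem it lies in the completion of that field. So for every $n$
there is a function $s_0$, defined on an open subset of some $X_m\times K'$,
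such that $|s-s_0|\leq|p|^n$ on a neighbourhood of $x$.

\begin{prop}\label{model}
After replacements of the above kind, there are a flat projective model
$\CX/\CO_K$ of $X$ and a finite set $S\subset\CX(k)$ with the following
properties.
\begin{enumerate}
\item Every geometric point $x$ of $X_\infty$ with $\xi_0\circ\theta_x=0$
specialises to a point of $S$.
\item The formal completion of $\CX$ is covered by affine opens $\gW$ whose
generic fibres $W$ have a finite \'etale cover on which $\Omega^1$ is free.
\end{enumerate}
\end{prop}

\pfbegin
The $r^2$ entries of $\theta$ are sections of $\Omega^1\otimes\hO$ over
$X_\infty\times C$. For each set $I$ of $d$ entries let $s_I$ be their wedge
product, a section of $\omega\otimes\hO$. The $s_I(x)$ are the Pl\"ucker
coordinates of the image of $\theta_x$. They have no common zero, because
$\theta_x$ is injective.

Near each point choose an $s_I$ of largest absolute value, and approximate all
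the $s_I$ as above. By quasi-compactness we may then assume that $X$ has a
finite affinoid cover $\{W_j\}$, with sections $s_{I,j}\in\omega(W_j)$, such
that one of them, say $e_j$, generates $\omega|_{W_j}$ and
\[ |s_{I,j}/e_j|\leq1,\qquad |(s_I-s_{I,j})/e_j|\leq|p| \]
for all $I$, everywhere above $W_j$. On $W_j\cap W_{j'}$ it follows that
$|e_j/e_{j'}|=1$ and that $|(s_{I,j}-s_{I,j'})/e_j|\leq|p|$.

Blow up a flat projective model of $X$ inside its special fibre and normalise.
By Raynaud's theorem we obtain in this way a normal projective model $\CX'$ on
which each $W_j$ is the generic fibre of a formal open. Since $\CX'$ is normal,
the functions on a formal open are the power bounded functions on its generic
fibre. So the $e_j$ are local generators of a line bundle on the formal
completion. By formal GAGA it comes from a line bundle $\CM$ on $\CX'$ which
extends $\omega$. For each $I$ the $s_{I,j}$ glue to a section $\bar s_I$ of
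$\CM$ on the special fibre $\CX'_k$. These sections generate $\CM|_{\CX'_k}$
and define a morphism $\phi$ from $\CX'_k$ to a projective space. It sends the
specialisation of a geometric point $x$ to the reduction of the Pl\"ucker point
of the image of $\theta_x$.

By a theorem of Witaszek \cite{wi}, a line bundle on a projective
$\CO_K$-scheme is semiample if its restrictions to both fibres are semiample.
Thus $\CM$ is semiample. Let $c:\CX'\ra\CX$ be the associated contraction, so
that $c_*\CO_{\CX'}=\CO_\CX$ and a power of $\CM$ is the pull-back of an ample
bundle. As $\omega$ is ample, $c$ is an isomorphism on generic fibres. A curve
in $\CX'_k$ is contracted by $c$ if and only if $\CM$ has degree zero on it,
that is, if and only if it is contracted by $\phi$.

Let $\bar\Sigma$ be the finite set of reductions of Pl\"ucker points of the
$d$-dimensional members of $\Sigma$. Then $S=c(\phi^{-1}\bar\Sigma)$ is finite
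and satisfies (1). After enlarging $K$ its points are rational.

The closed fibres of $c$ are connected, so $\phi$ is constant on each of them.
Hence the open set $\bar s_I\neq0$ is the preimage of an open subset of
$\CX_k$, and these subsets cover $\CX_k$. Let $\gW$ be a connected affine formal
open inside one of them. Above its generic fibre $W$, the $d$ entries of
$\theta$ indexed by $I$ form a basis of $\Omega^1\otimes\hO$. The universal
pro-finite \'etale cover $\widetilde W=\varprojlim W'$ of $W$ maps to
$X_\infty\times C$ and is affinoid perfectoid, so $\varinjlim\CO(W')$ is dense
in $\hO(\widetilde W)$ (see the proof of proposition 4.8, and lemma 4.10, of
\cite{s2}). A close enough approximation to our basis is a basis of
$\Omega^1_{W'}$ for some $W'$. This proves (2).
\pfend

Let $\gW$ be a flat formal scheme of finite type over $\CO_K$, and let $Y$ be an
adic space over its generic fibre. We write $\Psi(Y/\gW)$ for the derived direct
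image of $\Q_l^{ac}$ under the specialisation map from the \'etale site of
$Y\times C$ to that of $\gW\times k^{ac}$. If $\gW$ is the completion of a
scheme of finite type and $Y$ is its generic fibre, this is the usual complex
of nearby cycles (theorem 3.5.13 of \cite{hu}).

We will use the following theorem of Gabber (5.1.2 of \cite{bb}). Take a scheme
of finite type over $k[t]$ which is smooth of relative dimension $n$ away from
$t=0$. Then the $j$-th graded piece of the monodromy filtration on the perverse
sheaf $R\Psi\Q_l^{ac}[n]$ at $t=0$ is pure of weight $n+j$.

\begin{prop}\label{punct}
Suppose that $\gW$ is affine, with smooth generic fibre $W$ of pure dimension
$d$. Let $W'\ra W$ be finite \'etale with $\Omega^1_{W'}$ free, and let
$y\in\gW(k)$. Let $V$ be a representation of $\Gal(K^{ac}/K)$ such that the
skyscraper sheaf $V$ at $y$ is a Galois equivariant direct summand of
$\Psi(W'/\gW)[d]$. Then $V$ is pure of weight $d$.
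\end{prop}

\pfbegin
We first reduce to a rational subset of a torus. Embed $W'$ as a closed
subspace of a polydisc $\B^c$, and hence of $\B^c\times\B^d$. The conormal
bundle of the second embedding is the sum of that of the first and
$\CO^d\cong\Omega^1_{W'}$. It is therefore free of rank $c$. Lift a basis to
functions $f_1,\dots,f_c$ which vanish on $W'$. By Nakayama's lemma they
generate the ideal of $W'$ on a rational neighbourhood. For small $\epsilon$,
the part of this neighbourhood where all $|f_i|\leq\epsilon$ is isomorphic to
$W'\times\B^c$, by the inverse function theorem (compare theorem 1.18 of
\cite{ki}). A polydisc is isomorphic to a rational subset of a torus. So
$W'\times\B^c$ is isomorphic to a rational subset $P$ of $\T^n$, where $n=c+d$.

Put $\gW_1=\gW\times\widehat{\A}^c$. The normalisation of $\gW$ in $W'$ is
algebraisable \cite{el}, so we may apply smooth base change. It shows that the
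constant perverse sheaf $V[c]$ on $\{y\}\times\A^c$ is a direct summand of
$\Psi(P/\gW_1)[n]$.

Let $\varpi$ be a uniformiser of $K$, and let $K_\infty$ be the completion of
$K(\varpi^{1/p^\infty})$. Its tilt is the completed perfection of $k((t))$. We
restrict all Galois actions to the absolute Galois group of $K_\infty$, which is
also that of $k((t))$. This loses neither the monodromy operator nor the lifts
of Frobenius. Let $\widetilde P$ be the preimage of $P$ in the perfectoid torus
over $K_\infty$. Geometrically $\widetilde P\ra P$ is a pro-$p$ cover, so
normalised traces make $\Psi(P/\gW_1)$ a direct summand of
$\Psi(\widetilde P/\gW_1)$.

By theorem 6.3 of \cite{s1}, the tilt of $\widetilde P$ is a rational subset of
the tilted torus. It is thus the completed perfection of a rational subset
$P'=\{|g_i|\leq|g_0|\}$ of the torus over $k((t))$. We may take the $g_i$ to be
Laurent polynomials over $k[t]$, with $g_1$ a power of $t$. Let $A$ be the
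normalisation of $k[t][T_1^{\pm1},\dots,T_n^{\pm1},g_i/g_0]$. Then $P'$ is the
generic fibre of the $t$-adic completion of $A$, and $A[1/t]$ is smooth over
$k[t^{\pm1}]$ of relative dimension $n$.

Modulo topologically nilpotent elements, $\CO^+(\widetilde P)$ is the
perfection of $A/tA$. It is also integral over the coordinate ring of
$\gW_1\times k$, because $\widetilde P$ is a limit of finite covers of
$W\times\B^c$. After composing with a power of Frobenius we get a finite
$k$-morphism
\[ h:(\Spec A/tA)_{\mathrm{red}}\lra\gW_1\times k. \]
Tilting and perfection identify the geometric \'etale sites of $\widetilde P$
and $P'$ (section 7 of \cite{s1}). They do so compatibly with specialisation,
since the two lifts of an \'etale algebra over $\CO^+(\widetilde P)/\varpi$ are
tilts of one another. Therefore
\[ \Psi(\widetilde P/\gW_1)\cong h_*R\Psi_{\Spec A}\Q_l^{ac}. \]

The functor $h_*$ is exact on perverse sheaves and preserves purity. The
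monodromy filtration is compatible with direct sums. Gabber's theorem now shows
that the $j$-th graded piece of $V[c]$ on $\A^c$ is pure of weight $c+d+j$. So
the $j$-th graded piece of $V$ has weight $d+j$.
\pfend

\section{Computing the cohomology of $\CL_{\xi,m}$}\label{comp}

We begin with two lemmas about a single disc. In them $C$ may be replaced by
any complete algebraically closed extension. Let $D$ be the closed unit disc
over $C$ with coordinate $z$, and let $D_n$ be the subdisc $\val(z)\geq n$. The
Picard group of $D$ is trivial. So every class in $H^1(D,\Z/p^m\Z)$ is the
Kummer class of a function
\begin{equation}\label{unit}
f=1+\sum_{j\geq1}f_jz^j,\qquad\val(f_j)>0.
\end{equation}

Let $\LL$ be a $\Z_p$-local system on $D$ whose fibre at $0$ is identified with
$\Z_p^r$. Write $\rho:\pi_1(D,0)\ra GL_r(\Z_p)$ for its monodromy, and
$\Theta\in M_r(C)$ for the value of $\theta(d/dz)$ at $0$. Let $\xi\in\Xi$. It
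is important that the constants below depend on none of these data.

\begin{lem}\label{kummer}
Suppose that $m\geq20$ and that $\rho\equiv1\bmod p^m$. Write $\rho=1+p^m\kappa$,
so that $\xi\circ\kappa\bmod p^m$ is a homomorphism. If this homomorphism is the
Kummer class of the function \eqref{unit}, then
\[ \xi(\Theta)\equiv p^mf_1\bmod p^{2m-7}. \]
\end{lem}

\pfbegin
Restrict to the circle $\T\subset D$ with coordinate $T=1+z$. Put
$R=\CO_C\langle T^{\pm1}\rangle$ and
$R_\infty=\CO_C\langle T^{\pm1/p^\infty}\rangle$. Let $\bar R$ be the ring of
sections of $\hO^+$ on the universal pro-finite \'etale cover of $\T$ based at
$T=1$, and let $\Delta$ be the Galois group of this cover. Let
$\tau:\Delta\ra\Z_p$ be the Kummer character of $T$, and let $\Delta'$ be its
kernel. We use three standard facts.
\begin{itemize}
\item[(a)] We have $\bar R^{\Delta'}=R_\infty$, and for $i>0$ the group
$H^i(\Delta',\bar R)$ is killed by the maximal ideal of $\CO_C$. This is almost
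purity \cite{s2}. In particular $p$ kills $H^1(\Delta',\bar R/p^n)$ and the
cokernel of the injection $R_\infty/p^n\ra(\bar R/p^n)^{\Delta'}$.
\item[(b)] We have $R_\infty=R\oplus R'$, where $R'$ is topologically spanned by
the non-integral powers of $T$, and $(\gamma-1)R'\supset pR'$.
\item[(c)] The Kummer cocycle $\kappa_f$ of $f$ is cohomologous in
$\bar R[1/p]$ to $(Tf'/f)\tau$ (lemma 3.24 of \cite{s3}).
\end{itemize}

We claim that there are $P\in1+p^{m-2}M_r(\bar R)$ and $Q\in1+p^{m-1}M_r(R)$
with
\begin{equation}\label{period}
\rho(\sigma)\sigma(P)=PQ^{\tau(\sigma)}\qquad(\sigma\in\Delta).
\end{equation}
This is the usual successive approximation (compare \cite{fa}). Suppose that a
cocycle is $\equiv1\bmod p^n$ on $\Delta'$, with $n\geq m$. By (a), a change of
basis $\equiv1\bmod p^{n-1}$ makes it $\equiv1\bmod p^{2n-2}$ there. In the
limit $\rho$ becomes trivial on $\Delta'$. It is then given by the matrix of
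$\gamma$, which has the form $1+A+A'$ with $A\in p^{m-1}M_r(R)$ and
$A'\in p^nM_r(R')$, where $n\geq m-1$. By (b) we can write $A'=(1-\gamma)Y$ with
$Y\in p^{n-1}M_r(R')$. The change of basis $1+Y$ preserves this form and
replaces $n$ by $n+m-3$. Iterating proves the claim.

The columns of $P$ form a basis as in (S2). Hence
\[ \theta(T\,d/dT)=P(\log Q)P^{-1}\equiv Q-1\bmod p^{2m-4}. \]
On the other hand, expanding \eqref{period} gives
\[ p^m\kappa(\sigma)+(\sigma-1)P\equiv\tau(\sigma)(Q-1)\bmod p^{2m-4}. \]
Applying $\xi$, we see that $p^m\kappa_f-\xi(Q-1)\tau$ is a coboundary in
$\bar R/p^{2m-4}$. By (a) and (b) the torsion in $H^1(\Delta,\bar R)$ is killed
by $p^2$. So (c) shows that $g\tau$ is a coboundary in $\bar R/p^{2m-4}$, where
\[ g=p^2\bigl(p^mTf'/f-\xi(Q-1)\bigr)\in R. \]
Say $g\tau(\sigma)=(\sigma-1)b$. Then $b$ is fixed by $\Delta'$, so $pb$ lies in
$R_\infty/p^{2m-4}$ and $pg=(\gamma-1)(pb)$. Projecting to $R$ gives
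$pg\equiv0\bmod p^{2m-4}$. Now evaluate at $T=1$.
\pfend

\begin{lem}\label{disc}
Let $e\geq0$ and $m\geq4e+20$ be integers. There is an integer $n=n(e,m)\geq0$
with the following property. Suppose that $\rho\equiv1\bmod p^{20}$ and that
$\val\xi(\Theta)\leq e$. Then $\rho\equiv1\bmod p^m$ on $\pi_1(D_n,0)$, and the
rank one sheaves on $D_n$ with monodromy $\psi(\pm p^{-2m}\xi(\rho-1))$ have no
cohomology in any degree.
\end{lem}

\pfbegin
Suppose that $\rho\equiv1\bmod p^i$ on some disc, with $i\geq20$. The entries of
$p^{-i}(\rho-1)\bmod p^{20}$ are then Kummer classes of functions of the form
\eqref{unit}. Multiply the radius by $|p|^{22}$. These functions become
$\equiv1\bmod p^{22}$, and so become $p^{20}$-th powers. On the smaller disc we
therefore have $\rho\equiv1\bmod p^{i+20}$. By induction $\rho\equiv1\bmod p^m$
on $D_a$, where
\[ a=\lceil11m/10\rceil\leq6m/5. \]

Apply lemma \ref{kummer} to $D_a$ with the coordinate $w=z/p^a$. This replaces
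$\Theta$ by $p^a\Theta$. Since $a+e<2m-7$, the Kummer function
$f=1+\sum f_jw^j$ satisfies
\[ \val(f_1)=\val\xi(p^a\Theta)-m\leq b,\qquad\text{where } b=a+e-m. \]
Put $n=a+b$. For $j\geq2$ we have $\val(f_jp^{jb})>2b\geq\val(f_1p^b)$. So the
linear term of $f$ dominates on $D_n$, and $f$ maps $D_n$ isomorphically onto
the disc
\[ D'=\{y:\val(y-1)\geq\val(f_1)+b\}. \]
Note that $\val(f_1)+b\leq2b\leq m$.

Our sheaves are thus obtained from the Kummer cover $\{y:y^{p^m}\in D'\}$ of
$D'$ by means of faithful characters of $\mu_{p^m}$. The preimage of a closed
disc under a polynomial is a finite disjoint union of closed discs. As $l\neq p$,
the cover has cohomology only in degree $0$. It contains the disc
$\val(y-1)\geq1/(p-1)$, since $\val(y^{p^m}-1)\geq m$ there. This disc is
connected and contains $\mu_p$. So $\mu_p$ preserves the component of $1$, and
hence every component. Thus no faithful character of $\mu_{p^m}$ occurs in
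degree $0$.
\pfend

We return to the tower $X_\infty\ra X$. The next proposition is the principle
of stationary phase.

\begin{prop}\label{phase}
Let $Z$ be a quasi-compact open subset of the rigid space $X\times C$, with
preimage $Z_m$ in $X_m\times C$. Suppose that $\xi_0\circ\theta_x\neq0$ for
every geometric point $x$ of $X_\infty$ above $Z$. Then there is an $m_0$ such
that
\[ R\Gamma(Z_m,\CL_{\pm\xi,m})=0 \]
whenever $m\geq m_0$ and $\xi\equiv\xi_0\bmod p^{m_0}$.
\end{prop}

\pfbegin
The preimage of $Z$ in $X_\infty\times C$ is quasi-compact. It is covered by
open sets of the form $|\xi_0(\theta(\partial))|\geq|p|^e$, where $\partial$ is
a locally defined vector field. So for some $m_1\geq20$ the space $Z_{m_1}$ is a
finite union of affinoids $W$ with the following property: there are a vector
field $\partial$ on $W$ and an integer $e\geq0$ such that
\begin{equation}\label{bound}
\val\xi_0(\theta_x(\partial))\leq e
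\end{equation}
for all geometric points $x$ of $X_\infty$ above $W$. Intersections of these
affinoids have the same property. By the \v{C}ech spectral sequence it suffices
to treat a single $W$.

After multiplying $\partial$ by a power of $p$ and increasing $e$, the series
$\exp(z\partial)$ converges and defines a morphism
\[ \alpha:D\times W\lra W. \]
Its restriction to $\{0\}\times W$ is the identity, and its derivative along
$\{0\}\times W$ sends $d/dz$ to $\partial$. The matrix $\theta(\partial)$ is
bounded above $W$. So \eqref{bound} remains true when $\xi_0$ is replaced by any
sufficiently close $\xi$. Fix such a $\xi$, let $m\geq\max(m_1,4e+20)$, and put
$n=n(e,m)$.

Let $\CF$ be the direct image of $\CL_{\pm\xi,m}$ from $Z_m$ to $Z_{m_1}$,
restricted to $W$. We must show that $R\Gamma(W,\CF)=0$. Let $y\in W(C')$ be a
geometric point, and pull $\LL$ back along $\alpha(\cdot,y):D\times C'\ra
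W\times C'$. The result is trivial modulo $p^{20}$. A point $x\in X_\infty(C')$
above $y$ trivialises its fibre at $0$, and then $\Theta=\theta_x(\partial)$ by
(S1). So lemma \ref{disc} applies for every such $x$. It shows that the cover
$Z_m\ra Z_{m_1}$ splits when pulled back to $D_n\times\{y\}$, and that
$\CL_{\pm\xi,m}$ has no cohomology on any sheet. Thus
\[ R\Gamma(D_n\times\{y\},\alpha^*\CF)=0. \]

The higher direct images of $\alpha^*\CF$ under the projection
$D_n\times W\ra W$ are overconvergent, and their stalks at geometric points are
the cohomology groups of the fibres (propositions 2.6.1 and 8.2.3 of
\cite{hu}). They therefore vanish, and so does
$R\Gamma(D_n\times W,\alpha^*\CF)$. But the identity map of $R\Gamma(W,\CF)$
factors as
\[ R\Gamma(W,\CF)\stackrel{\alpha^*}{\lra}R\Gamma(D_n\times W,\alpha^*\CF)
   \lra R\Gamma(\{0\}\times W,\CF). \]
Hence $R\Gamma(W,\CF)=0$.
\pfend

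It remains to put the pieces together and prove theorem \ref{tower}. Let $\CX$
and $S$ be as in proposition \ref{model}. Write $\bar X=\CX\times k^{ac}$, and
let $i:S\ra\bar X$ be the inclusion. Let $Z$ be the set of points which
specialise into $\bar X-S$. It is open and quasi-compact, and it satisfies the
hypothesis of proposition \ref{phase}. Take $m$ and $\xi$ as in that
proposition.

Let $\Psi_\pm$ be the nearby cycles on $\bar X$ of the direct image of
$\CL_{\pm\xi,m}[d]$ under $X_m\ra X$. These are perverse sheaves, and they are
Verdier dual to each other up to a twist (section 4 of \cite{il}). We have
\[ R\Gamma(\bar X,\Psi_+)=R\Gamma(X_m\times_KK^{ac},\CL_{\xi,m})[d]. \]
Proposition \ref{phase} gives $R\Gamma(\bar X-S,\Psi_\pm)=0$. By duality
$R\Gamma_c(\bar X-S,\Psi_+)=0$ as well. So both of the maps
\[ R\Gamma(S,i^!\Psi_+)\lra R\Gamma(\bar X,\Psi_+)\lra R\Gamma(S,i^*\Psi_+) \]
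are isomorphisms. Since $S$ is finite and $\Psi_+$ is perverse, the left hand
side lies in degrees $\geq0$ and the right hand side in degrees $\leq0$. Hence
$\CL_{\xi,m}$ has cohomology only in degree $d$, and
\[ H^d(X_m\times_KK^{ac},\CL_{\xi,m})=\bigoplus_{y\in S}V_y, \]
where $V_y$ is the stalk of $\Psi_+$ at $y$. Moreover the composite
\[ i_*i^!\Psi_+\lra\Psi_+\lra i_*i^*\Psi_+ \]
is an isomorphism. So each skyscraper sheaf $V_y$ is a Galois equivariant
direct summand of $\Psi_+$.

Given $y\in S$, choose a neighbourhood $\gW$ of $y$ as in proposition
\ref{model}(2). Choose a finite \'etale cover $W'$ of $W\times_XX_{2m}$ on which
$\Omega^1$ is free. Over $\gW$ the sheaf $\Psi_+$, and hence $V_y$, is a direct
summand of $\Psi(W'/\gW)[d]$. By proposition \ref{punct}, $V_y$ is pure of
weight $d$. This proves theorem \ref{tower}, and with it theorems \ref{mt} and
\ref{asym} and corollary \ref{indep}.

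\end{document}
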